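# The Symmetric Circulant TSP is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the traveling salesman problem with a symmetric circulant cost matrix is strongly NP-hard, which settles a long-standing open problem. Hardness holds for metric instances with only three distinct costs. We also show that there is a constant $k$ for which the $k$-stripe problem, with the number of cities written in binary, is NEXP-complete. Unlike the two-stripe problem, it is therefore unconditionally not in P. Finally, the edge-length polytope of the circulant TSP has no linear extended formulation of polynomial size. All three results follow from one reduction from square tiling.

## 1. Introduction

The cities of a *symmetric circulant TSP* instance are the elements of $\mathbb Z_n=\{0,\dots,n-1\}$. The *length* of an edge $\{u,v\}$ is $\min(|u-v|,\,n-|u-v|)$, and all edges of length $\ell$ have the same cost $c_\ell$. A *tour* is a Hamiltonian cycle. The decision problem asks whether some tour costs at most a given bound. There are two input models.

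- In the **explicit problem**, all of $c_1,\dots,c_{\lfloor n/2\rfloor}$ are listed. This is polynomially equivalent to giving the cost matrix.
- In the **$k$-stripe problem**, at most $k$ lengths have finite cost. These lengths, their costs, and $n$ are written in binary.

### Previous work

Circulant instances go back to Garfinkel's work on wallpaper waste [7]. Their complexity is a frequently cited open problem [2, 11, 12], and the explicit problem has been conjectured to be NP-hard (see [5]). The best previous results are as follows.

- A cheapest Hamiltonian path can be found greedily (Bach, Luby and Goldwasser; see [9]). The bottleneck version of the tour problem is polynomial (Burkard and Sandholzer [3]).
- There is a combinatorial lower bound and a 2-approximation algorithm, due to van der Veen, van Dal and Sierksma and to Gerace and Greco (see [12]).
- The problem is polynomial when $n$ is prime [7]. It is also polynomial when $n$ is the square of a prime, or when the costs take two values (Beal, Bouabida, Gutekunst and Rustad [1]).
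- The two-stripe problem is in P (Gutekunst, Jin and Williamson [12], building on Gerace and Greco [8]).
- The *edge-length polytope* $EL(n)\subseteq\mathbb R^{\lfloor n/2\rfloor}$ is the convex hull of the *length vectors* of tours, which count the edges of each length. Gutekunst [11] showed that it has $n^{\Omega(\log n)}$ vertices when $n$ is a power of 2.

Gutekunst, Jin and Williamson [12] end with three questions. Is the general problem polynomial? Does their result extend to any constant number of stripes? Is there an exact linear programming formulation?

### New results

**Theorem 1.** *Fix integers $\alpha<\beta<\gamma$. The explicit symmetric circulant TSP is NP-complete even when all costs lie in $\{\alpha,\beta,\gamma\}$. This remains true if $n$ is required to be a product of two distinct primes, or if $n$ is required to be a power of 3.*

The costs $\{2,3,4\}$ satisfy the triangle inequality, so the metric problem is strongly NP-hard. So is the asymmetric circulant TSP, which contains the symmetric one. By [1], three cost values is the fewest possible unless P = NP.

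**Theorem 2.** *There is a constant $k_0$ such that, for every fixed $k\ge k_0$, the $k$-stripe symmetric circulant TSP is NEXP-complete, even when all finite costs are 0 or 1. In particular, it is in neither P nor NP.*

The *extension complexity* of a polytope is the least number of facets of a polyhedron that maps affinely onto it.

**Theorem 3.** *There is an $\varepsilon>0$ such that, for infinitely many $n$, both the number of vertices and the extension complexity of $EL(n)$ are at least $2^{n^\varepsilon}$.*

Theorem 1 uses only the NP-hardness of Clique. Theorem 2 uses a tiling theorem of Gottesman and Irani, and Theorem 3 uses the known lower bound for the correlation polytope. Both are stated in Section 6.

## 2. The reduction

A *tiling instance* consists of a finite set $\Sigma$ of tiles, relations $H,V\subseteq\Sigma^2$, disjoint sets $\Sigma_0,\Sigma_1\subseteq\Sigma$, and an odd integer $N\ge3$. A *tiling* is a map $\tau:\{0,\dots,N-1\}^2\to\Sigma$ such that, wherever the terms are defined,

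$$(\tau(x,y),\tau(x+1,y))\in H,\qquad(\tau(x,y),\tau(x,y+1))\in V,$$

and such that $\tau(0,0)\in\Sigma_0$ and $\tau(N-1,N-1)\in\Sigma_1$. Its *tile vector* in $\mathbb R^\Sigma$ counts the occurrences of each tile.

**Theorem 4.** *Given a tiling instance, one can compute an odd integer $q_0\le(|\Sigma|N)^{O(1)}$, in time polynomial in $|\Sigma|$ and $\log N$, with the following property.*

*Let $q\ge q_0$ be odd, let $r\ge(2q^2)^8$, and let $n=qr$. In time polynomial in $|\Sigma|$ and $\log n$, one can compute a set $S$ of $O(|\Sigma|^2)$ lengths, none divisible by $q$, for which (a) and (b) below hold. Here a tour of $\mathbb Z_n$ is called **tight** if it has $n-q$ edges of length $q$ and $q$ edges with lengths in $S$.*

*(a) A tight tour exists if and only if a tiling exists.*

*(b) Some linear map sends the set of length vectors of tight tours onto the set of tile vectors of tilings.*

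The difficulty is that a circulant cost sees only how often each length is used. It sees neither the positions nor the order of the edges. We must therefore enforce local constraints using global counts alone. The proof has three steps.

1. Section 3 encodes a tiling as an integer function on the grid that is constrained only through its differences.
2. Section 4 encodes such a function as a directed Hamiltonian cycle on $\mathbb Z_q$ with prescribed numbers of steps of eight types. This is the main step. A parity argument splits the steps other than $+1$ into two closed walks, and short backward steps force these walks to run through the same grid cells. One walk checks the rows and the other checks the columns.
3. Section 5 enforces the eight counts, and the direction of every step, by a symmetric instance on $\mathbb Z_{qr}$.

Some ingredients have precedents. Codenotti, Gerace and Vigna [4] used Sidon-type sets to prove that Clique and Coloring are hard on circulant graphs. Parity obstructions to directed Hamiltonian cycles in Cayley graphs go back to Rankin [16]. Tours that traverse each residue class in one piece, in either direction, appear in [8, 12].

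## 3. From tilings to height functions

Put $m=N^2$, which is odd. Identify the cell in column $x$ and row $y$ with its *index* $x+Ny\in\{0,\dots,m-1\}$. Row 0 is at the bottom.

### Labels and arcs

A *label* is an element of $\Lambda=\Sigma\times\{0,1\}\times\mathbb Z_3$. It is *even* or *odd* according to its second coordinate. We define four families of arcs between labels, where $y,y'$ range over $\mathbb Z_3$.

- **Row arcs:** $(s,e,y)\to(s',1-e,y)$ for $(s,s')\in H$ and $e\in\{0,1\}$; and $(s,0,y)\to(s',0,y+1)$ for all $s,s'\in\Sigma$.
- **Up arcs:** $(s,0,y)\to(s',0,y+1)$ for $(s,s')\in V$.
- **Down arcs:** $(s',1,y+1)\to(s,1,y)$ for $(s,s')\in V$.
- **Closing arcs:** $(s,0,y)\to(s',0,y')$ for $s\in\Sigma_1$ and $s'\in\Sigma_0$.

The second kind of row arc serves to pass from the end of one row to the start of the next. No arc is a loop, and no row arc joins two odd labels.

Number the labels $1,\dots,|\Lambda|$ and let $Q=4|\Lambda|^4+1$. Give the label numbered $z$ the code

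$$p(z)=z+Qz^2+Q^2z^3+Q^3z^4 .$$

The base-$Q$ digits of a sum of four codes are the first four power sums of the four numbers. Newton's identities then give the following property.

**(P)** *A sum of four codes determines the multiset of the four labels.*

By padding, the same holds for sums of two codes. Hence, for $\lambda\ne\mu$, the number $p(\mu)-p(\lambda)$ determines the ordered pair $(\lambda,\mu)$. We call this number the *value* of the arc $\lambda\to\mu$. Let $A,U,D,C\subseteq\mathbb Z\setminus\{0\}$ be the sets of values of the row, up, down and closing arcs, respectively.

### Height functions

A *height function* is a map $f:\{0,\dots,m-1\}\to\mathbb Z$ such that

$$
\begin{aligned}
f(i+1)-f(i)&\in A &&\text{for } 0\le i<m-1,\\
f(0)-f(m-1)&\in C,\\
f(i+N)-f(i)&\in U &&\text{for } 0\le i<m-N \text{ in an even column},\\
f(i)-f(i+N)&\in D &&\text{for } 0\le i<m-N \text{ in an odd column}.
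\end{aligned}
$$

The $m$ numbers in the first two lines are the *cyclic differences* of $f$. Each is the value of a unique arc. The *tile vector* of $f$ counts, for each $s\in\Sigma$, the cyclic differences whose arc starts at a label with tile $s$.

**Lemma 5.** *The tile vectors of height functions are exactly the tile vectors of tilings. In particular, a height function exists if and only if a tiling exists.*

*Proof.* Given a tiling $\tau$, set

$$f(x+Ny)=p\big(\tau(x,y),\ x\bmod 2,\ y\bmod 3\big).$$

Since $N-1$ is even, this is a height function, and it has the same tile vector as $\tau$.

Conversely, let $f$ be a height function. Orient the edges of the $N\times N$ grid as follows: horizontal edges point right, and vertical edges point up in even columns and down in odd columns. Each grid edge $i\to j$ carries the unique arc of value $f(j)-f(i)$. This is a row, up or down arc, according to the direction of the edge.

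Suppose $i\to j$ carries $\lambda\to\mu$. In the *forward reading*, this edge assigns $\lambda$ to $i$ and $\mu$ to $j$. In the *backward reading*, it assigns $\mu$ to $i$ and $\lambda$ to $j$. A unit square is *consistent* in a reading if, at each corner, its two incident edges assign the same label.

*Step 1: every unit square is consistent in some reading.* A unit square consists of a directed path $P_1\to P_2\to P_3\to P_4$, whose first and last edges are vertical, together with a horizontal edge $P_1\to P_4$. Let the vertical edges $P_1P_2$ and $P_3P_4$ carry $\lambda_1\to\lambda_2$ and $\lambda_3\to\lambda_4$. Let the horizontal edges $P_2P_3$ and $P_1P_4$ carry $\mu_2\to\mu_3$ and $\mu_1\to\mu_4$.

The three values along the path add up to the value on $P_1P_4$. By (P), we have an equality of multisets

$$\{\mu_2,\mu_4,\lambda_1,\lambda_3\}=\{\mu_1,\mu_3,\lambda_2,\lambda_4\}.$$

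One vertical arc joins two even labels and the other joins two odd labels, so $\lambda_1,\dots,\lambda_4$ are distinct. Therefore

$$\{\mu_1,\mu_3\}=\{\lambda_1,\lambda_3\},\qquad\{\mu_2,\mu_4\}=\{\lambda_2,\lambda_4\}.$$

This leaves four possibilities. In two of them, one row arc joins $\lambda_1$ with $\lambda_2$ and the other joins $\lambda_3$ with $\lambda_4$. These are impossible because no row arc joins two odd labels. Hence $(\mu_1,\mu_2,\mu_3,\mu_4)$ equals either $(\lambda_1,\lambda_2,\lambda_3,\lambda_4)$ or $(\lambda_3,\lambda_4,\lambda_1,\lambda_2)$. The square is consistent in the forward reading in the first case, and in the backward reading in the second.

*Step 2: the reading is the same for all squares.* In a consistent square, each corner receives a label with the parity of its column, since that label comes from a vertical arc. So the arc on either horizontal edge determines the reading. It follows that all squares in one vertical strip use the same reading.

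Suppose two neighboring strips use different readings. Take two consecutive edges of their common column, carrying $\lambda\to\lambda'$ and then $\mu\to\mu'$. In each strip, both edges agree at their common cell with the horizontal edge there. The forward strip thus gives $\lambda'=\mu$, and the backward strip gives $\lambda=\mu'$. So the two arcs form a directed 2-cycle. This is impossible, because they either both add $1$ to the $\mathbb Z_3$-coordinate or both subtract $1$.

*Step 3: we may assume the reading is forward.* Put $i^*=m-1-i$ and $f^*(i)=-f(i^*)$. The map $i\mapsto i^*$ rotates the grid by a half turn and preserves column parity, and

$$f^*(j)-f^*(i)=f(i^*)-f(j^*).$$

So $f^*$ is a height function with the same multiset of cyclic differences as $f$. Its forward reading is the rotated backward reading of $f$. Replace $f$ by $f^*$ if necessary.

*Step 4: the tiling.* All edges at a cell $i$ now assign it the same label $\lambda(i)$. Since the grid is connected, $f(i)-p(\lambda(i))$ is constant. Let $\tau(i)$ be the tile of $\lambda(i)$.

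The vertical edges show that $\tau$ respects $V$. The horizontal edges carry row arcs between labels of different parities, so $\tau$ respects $H$. Finally, the cyclic differences of $f$ are the values of the arcs $\lambda(i)\to\lambda(i+1\bmod m)$. The last of these is a closing arc, which gives the corner conditions. Thus $\tau$ is a tiling with the same tile vector as $f$. ∎

## 4. From height functions to directed cycles with quotas

### Coordinates

Put $t=m+1$. Let $M$ be the maximum of $t$ and the absolute values of the elements of $A\cup U\cup D\cup C$. Set

$$L=(3m+1)M,\qquad K=2L+1,\qquad q_0=K^4 .$$

Then $q_0$ is odd and at most $(|\Sigma|N)^{O(1)}$. Fix an odd $q\ge q_0$, and write

$$\langle i,a,l,e\rangle=iK^3+aK^2+lK+e .$$

We call $i,a,l,e$ the *index*, *height*, *level* and *offset*.

On the box $[-L,L]^4\cap\mathbb Z^4$, this is the balanced base-$K$ representation. It turns lexicographic order into the order of the integers, and its values have absolute value at most $(q-1)/2$. In particular, it is **injective modulo $q$ on the box**. If an element of $\mathbb Z_q$ is represented by a vector in the box, we call that vector its *coordinates*.

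### Jumps and quotas

We use eight types of *jumps*. Type $j$ has a quota $\kappa_j$.

| Type | Jumps | Quota $\kappa_j$ |
|---|---|---|
| 1 | $0$ | $q-(3m+1)$ |
| 2 | $\langle0,0,0,-t\rangle$ | $m$ |
| 3 | $\langle1,a,0,t\rangle$ for $a\in A$ | $m-1$ |
| 4 | $\langle1-m,a,0,t\rangle$ for $a\in C$ | $1$ |
| 5 | $\langle N,a,0,1\rangle$ for $a\in U$, and $\langle-N,a,0,1\rangle$ for $a\in D$ | $m-N$ |
| 6 | $\langle1,a,0,1\rangle$ for $a\in A$ | $N-1$ |
| 7 | $\langle0,0,1,1\rangle$ | $1$ |
| 8 | $\langle1-m,a,-1,-m\rangle$ for $a\in C$ | $1$ |

The jumps are distinct modulo $q$, and their coordinates have absolute value at most $M$. The quotas are positive and sum to $q$.

For a permutation $\pi$ of $\mathbb Z_q$, define the permutation $\sigma$ by

$$\sigma(v)=\pi(v)-1 .$$

Call $\pi$ *admissible* if it is a single $q$-cycle and, for each $j$, there are exactly $\kappa_j$ vertices $v$ for which $\sigma(v)-v$ is a jump of type $j$ modulo $q$. We say that this jump *starts* at $v$ and *ends* at $\sigma(v)$.

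**Lemma 6.** *For every height function $f$, there is an admissible $\pi$ whose jumps of types 3 and 4 have the cyclic differences of $f$ as their heights.*

*Proof.* Subtract a constant so that $f(0)=0$. Then $|f(i)|\le mM$ for all $i$. Put

$$z_i=\langle i,f(i),0,0\rangle\quad(0\le i<m),\qquad E=\langle m-1,f(m-1),1,t\rangle ,$$

and put $z_m=q$, which equals $z_0=0$ in $\mathbb Z_q$. By the lexicographic ordering, $\{1,\dots,q\}$ is partitioned into the nonempty intervals

$$I_i=\{z_i+1,\dots,z_i+t\},\qquad G_i=\{z_i+t+1,\dots,z_{i+1}\}\qquad(0\le i<m).$$

We call the $I_i$ *pockets* and the $G_i$ *gaps*. The point $E$ lies in $G_{m-1}$ and is not its last element.

Let $i_1,\dots,i_m$ list the cells in *snake order*: up column 0, down column 1, up column 2, and so on. Then $i_1=0$ and $i_m=m-1$. Put $b_j=z_{i_j}+j$. This point lies in the pocket $I_{i_j}$ and is not its last element.

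Let $\sigma$ consist of the two cycles

$$(z_0+t,\ z_0,\ z_1+t,\ z_1,\ \dots,\ z_{m-1}+t,\ z_{m-1})\qquad\text{and}\qquad(b_1,\ b_2,\ \dots,\ b_m,\ E),$$

and let it fix every other vertex. The first cycle meets the quotas of types 2, 3 and 4, with the required heights. The snake order has $m-N$ vertical steps and $N-1$ horizontal steps, so the second cycle meets the quotas of types 5 and 6. The jumps $b_m\to E$ and $E\to b_1$ have types 7 and 8.

It remains to show that $\pi(v)=\sigma(v)+1$ is a single cycle. From $E$, it moves to $b_1+1$. Whenever it reaches $b_j+1$, it continues as

$$b_j+1\to\cdots\to z_{i_j}+t\to z_{i_j}+1\to\cdots\to b_j\to\sigma(b_j)+1,$$

where the dots denote zero or more steps of $+1$. This covers the pocket $I_{i_j}$. So between $E$ and $E+1$, the orbit makes a detour that covers all the pockets.

Apart from this detour, $\pi$ runs through each gap in increasing order. From the last point $z_{i+1}$ of $G_i$, it moves to the first point $z_{i+2}+t+1$ of $G_{i+2}$, with subscripts modulo $m$. Since $m$ is odd, one orbit covers all the gaps, and hence all of $\mathbb Z_q$. ∎

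**Lemma 7.** *Let $\pi$ be admissible. Then its jumps sum to zero as integers, and there is a height function whose cyclic differences are the heights of the jumps of types 3 and 4.*

*Proof.* The permutation $\sigma$ moves exactly $3m+1$ vertices. Around any cycle of $\sigma$, the sum of the jump vectors lies in the box and represents $0$ modulo $q$. So this sum is zero in all four coordinates. This proves the first assertion.

*Step 1: $\sigma$ has exactly two nontrivial cycles.* There are exactly $t=m+1$ jumps of types 5–8, and each has offset congruent to $1$ modulo $t$. All other offsets are divisible by $t$. So a cycle contains either all or none of the jumps of types 5–8. Let $B$ be the cycle containing them.

The permutation $\sigma$ is a product of two $q$-cycles, so it is even. A cycle of the even length $3m+1$ is an odd permutation. Hence $\sigma$ has another nontrivial cycle $R$.

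Let $R$ contain $u_j$ jumps of type $j$, for $j=2,3,4$. The offset and index coordinates give

$$u_2=u_3+u_4,\qquad u_3=(m-1)u_4 .$$

Since $R$ is nontrivial and $u_4\le1$, we get $(u_2,u_3,u_4)=(m,m-1,1)$. Thus $R$ consists of all jumps of types 2–4, and $B$ consists of exactly the $m+1$ jumps of types 5–8.

*Step 2: $R$ defines a function $f$.* Translate the vertex names so that the jump of type 4 ends at $0$. The coordinates of the vertices of $R$ are then the partial sums of its jump vectors, starting from $0$.

Along $R$, the index rises from $0$ to $m-1$ by jumps of type 3, and then returns to $0$ by the jump of type 4. Jumps of type 2 change only the offset. So there is a function $f$ on $\{0,\dots,m-1\}$ such that every vertex of $R$ has the form

$$\langle i,f(i),0,e\rangle\qquad\text{with } t\mid e. \tag{1}$$

The cyclic differences of $f$ are the heights of the jumps of types 3 and 4. Thus $f$ satisfies the conditions involving $A$ and $C$.

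*Step 3: every jump of type 2 passes over a vertex of $B$.* Such a jump starts at $z+t$ and ends at $z$, where $z=\langle i,f(i),0,e\rangle$ is as in (1). If $\sigma$ fixed all of $z+1,\dots,z+t-1$, then $\pi$ would contain the cycle

$$z+1\to z+2\to\cdots\to z+t\to z+1$$

of length $t<q$. So $\sigma$ moves some vertex

$$\langle i,f(i),0,e+j\rangle\qquad\text{with }1\le j\le t-1. \tag{2}$$

Choose one such vertex and call it the *witness* of the jump. Its offset is not divisible by $t$, so it is not on $R$ and must lie on $B$.

The coordinates of a witness determine $z$, by rounding the offset down to a multiple of $t$. Different jumps end at different vertices, so they have different witnesses. Hence exactly $m$ of the $m+1$ vertices of $B$ are witnesses. Call the remaining vertex $E$.

The coordinates of a witness have absolute value at most $2mM$. Following $B$ from a witness for at most $m+1$ jumps therefore stays inside the box. So every vertex of $B$ has coordinates, and along $B$ they change exactly by the jump vectors.

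*Step 4: the witnesses have distinct indices.* All witnesses have level 0. The jumps of types 7 and 8 change the level, so each of them starts or ends at $E$. Deleting $E$ from $B$ thus leaves a path $b_1\to\cdots\to b_m$ through the witnesses that uses exactly the jumps of types 5 and 6.

Each of these jumps raises the offset by 1. So the offsets of $b_1,\dots,b_m$ are $m$ consecutive integers, and none is divisible by $t=m+1$. They must be $e_0+1,\dots,e_0+m$ for a single multiple $e_0$ of $t$.

Consequently, every jump of type 2 ends at a vertex $\langle i,f(i),0,e_0\rangle$ with this same $e_0$. These $m$ vertices are distinct, so their indices are distinct. The indices of $b_1,\dots,b_m$ therefore list every cell exactly once.

*Step 5: this list is the snake order.* The two jumps leading from $b_m$ through $E$ to $b_1$ change the index by $1-m$ in total. So $b_m$ has index $m-1$ and $b_1$ has index $0$.

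The column of a cell is its index modulo $N$. A jump of type 5 preserves the column, and each of the $N-1$ jumps of type 6 advances it by one. So the path visits the columns $0,1,\dots,N-1$ in order. It covers each column in one stretch, using index steps $\pm N$ and repeating no cell.

The path starts at the bottom of column 0, so it must climb that column. It then moves to the top of column 1 and must descend, and so on. This is the snake order.

By (2), the witness of index $i$ has height $f(i)$. The definition of type 5 now gives $f(i+N)-f(i)\in U$ in even columns and $f(i)-f(i+N)\in D$ in odd columns. So $f$ is a height function. ∎

## 5. Enforcing quotas and directions

Let $W=2q^2$, let $r\ge W^8$, and let $n=qr$. Define weights

$$w_j=W^j\quad(1\le j\le7),\qquad w_8=-\sum_{j=1}^7\kappa_jW^j .$$

Since $\kappa_8=1$, we have $\sum_{j=1}^8\kappa_jw_j=0$. The numbers $|w_j|$ are distinct positive multiples of $W$, and each is at most $qW^7$.

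For a jump $d$ of type $j$, regarded as an integer, put

$$g(d)=1+d+qw_j .$$

Let $S$ be the set of all the numbers $|g(d)|$. It has $O(|\Sigma|^2)$ elements.

We have $|d|\le(q-1)/2$ and $d\ne-1$, so $0<|1+d|<q$. Hence $q$ does not divide $g(d)$. Also

$$|g(d)|<q+q^2W^7<q^3W^7\le n/2,$$

so $|g(d)|$ is a valid length.

Different jumps give different lengths. Indeed, suppose $g(d)=\pm g(d')$, where $d$ and $d'$ have types $j$ and $j'$. Then $|w_j\mp w_{j'}|<2$. This forces $j=j'$ and the plus sign, and then $d=d'$. We may therefore speak of *the jump of* an edge with length in $S$.

**Lemma 8.** *A multiset of jumps is the multiset of jumps of a tight tour of $\mathbb Z_n$ if and only if it is the multiset of jumps of an admissible permutation of $\mathbb Z_q$.*

*Proof.* The edges of length $q$ form $q$ disjoint cycles of size $r$, one on each residue class modulo $q$. From a given city, there are exactly two ways to traverse its whole class using these edges. Their net displacements are $\pm(r-1)q\equiv\mp q\pmod n$.

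*From a permutation to a tour.* Let $\pi$ be admissible, with jump $d_v$ at $v\in\mathbb Z_q$. Since $q$ is odd, we can choose signs $\delta_v\in\{\pm1\}$ with $\sum_v\delta_v=-1$.

Start at city 0. On entering the class $v$, traverse it with net displacement $q\delta_v$, and then take the step $g(d_v)$. This step leads to the class $v+1+d_v=\pi(v)$. Since $\pi$ is a single cycle, $q$ such rounds cover every city. By Lemma 7, $\sum_vd_v=0$, so the total displacement modulo $n$ is

$$q\sum_v\delta_v+\sum_v(1+d_v)+q\sum_j\kappa_jw_j=-q+q+0=0 .$$

The walk therefore closes up to a tight tour.

*From a tour to a permutation.* Orient a tight tour. It has exactly $q$ edges between different residue classes, so it traverses each class $v$ in one piece. Let the net displacement in this class be $q\delta_v$, where $\delta_v=\pm1$. The tour then leaves the class by a step $\epsilon_vg(d_v)$, for some jump $d_v$ and sign $\epsilon_v=\pm1$.

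Let $\nu_j$ be the sum of the signs $\epsilon_v$ over those $v$ for which $d_v$ has type $j$. Then $\sum_j|\nu_j|\le q$. Since the tour is closed,

$$q\sum_v\delta_v+\sum_v\epsilon_v(1+d_v)+q\sum_j\nu_jw_j\equiv0\pmod n. \tag{3}$$

The first two terms together have absolute value less than $2q^2<n/2$. The third has absolute value at most $q^3W^7\le n/2$. So the left side of (3) is zero as an integer, and

$$\Big|\sum_j\nu_jw_j\Big|<2q<W .$$

This sum is a multiple of $W$, so it vanishes:

$$\sum_{j=1}^7(\nu_j-\nu_8\kappa_j)\,W^j=0 .$$

Each coefficient has absolute value at most $q+q^2<W$. The lowest nonzero coefficient would have to be divisible by $W$, so all the coefficients are zero. Thus $\nu_j=\nu_8\kappa_j$ for every $j$, and

$$\sum_v\epsilon_v=\sum_j\nu_j=\nu_8\,q .$$

The left side is a sum of $q$ signs. It is odd, hence nonzero, and has absolute value at most $q$. Therefore $\nu_8=\pm1$ and all the $\epsilon_v$ are equal.

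Reversing the tour if necessary, assume that all $\epsilon_v=1$. Then exactly $\kappa_j$ of the jumps $d_v$ have type $j$. The map $\pi(v)=v+1+d_v$ describes the cyclic order in which the tour visits the classes, so it is a $q$-cycle. Hence $\pi$ is admissible. ∎

**Proof of Theorem 4.** The sets $A,U,D,C$, the number $q_0$ and the set $S$ are given by explicit formulas. They can be computed within the stated time bounds, without listing the cells of the grid. Part (a) follows from Lemmas 5–8.

For part (b), define a linear map $\Phi$ on length vectors as follows. Its coordinate $s\in\Sigma$ adds up the entries indexed by $|g(d)|$, over all jumps $d$ of type 3 or 4 whose height is the value of an arc starting at a label with tile $s$. By Lemmas 6–8, $\Phi$ maps the length vectors of tight tours onto the tile vectors of height functions. By Lemma 5, these are the tile vectors of tilings. ∎

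## 6. Proofs of the main theorems

In the setting of Theorem 4, give cost $\alpha$ to the length $q$, cost $\beta$ to the lengths in $S$, and cost $\gamma$ to all other lengths, where $\alpha<\beta<\gamma\le\infty$. Every tour must leave each residue class modulo $q$, so it has at least $q$ edges whose length is not $q$. Therefore every tour satisfies

$$\text{cost}\ \ge\ (n-q)\alpha+q\beta,\qquad\text{with equality exactly for tight tours.} \tag{4}$$

### Proof of Theorem 1

Membership in NP is clear. For hardness, we use the standard encoding of Clique as a grid tiling (cf. Marx [15]). Suppose we must decide whether a graph $G$ has a clique of size $N\le|V(G)|$. By adding universal vertices, we may assume that $N$ is odd and at least 3.

The tiles are the tuples $(x,y,u,v)$, with $0\le x,y<N$ and $u,v\in V(G)$, such that $u=v$ if $x=y$, and $uv\in E(G)$ if $x\ne y$. The relations $H$ and $V$ consist of all pairs of tiles of the following forms:

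$$H:\ \big((x,y,u,v),\,(x+1,y,u',v)\big),\qquad V:\ \big((x,y,u,v),\,(x,y+1,u,v')\big).$$

Let $\Sigma_0$ consist of the tiles with $x=y=0$, and $\Sigma_1$ of those with $x=y=N-1$.

In any tiling, the cell $(x,y)$ holds a tile $(x,y,u_x,v_y)$, where $u_x$ depends only on $x$ and $v_y$ only on $y$. The diagonal cells force $u_x=v_x$. The other cells then say that $u_0,\dots,u_{N-1}$ form a clique. Conversely, every clique of size $N$ gives a tiling.

Apply Theorem 4 with $q=q_0$ and $r=(2q^2)^8$. Then $n$ is polynomial in $|V(G)|$, so the whole cost matrix can be written in polynomial time. By (4), a tour of cost at most $(n-q)\alpha+q\beta$ exists if and only if $G$ has a clique of size $N$.

For the restrictions on $n$, take instead the least prime $q\ge q_0$ and then the least prime $r\ge(2q^2)^8$. By Bertrand's postulate both are polynomially bounded, so trial division finds them in polynomial time. Alternatively, take the least powers of 3 satisfying the same inequalities. ∎

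### Proof of Theorem 2

The problem is in NEXP, since one can guess the tour. For hardness we use the following result.

**Theorem (Gottesman and Irani [10]).** *There are a fixed finite tile set $T$, fixed horizontal and vertical relations on $T$, and a fixed tile $s_*\in T$ for which the following problem is NEXP-complete: given $N'$ in binary, decide whether the $N'\times N'$ grid can be tiled, respecting the relations, with $s_*$ in all four corners.*

We may assume $N'\ge2$. We convert this problem to the format of Section 2 in two steps.

First we reduce four corner conditions to two. Use tiles $(s,a,b)\in T\times\{0,1,2\}^2$, subject to $s=s_*$ whenever $a$ and $b$ are both nonzero. Keep the original relations on $s$. In addition, require horizontal neighbors to have the same $a$, and vertical neighbors to have the same $b$. Prescribe $(s_*,1,1)$ at the bottom left and $(s_*,2,2)$ at the top right.

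Then $a$ and $b$ are both nonzero at all four corners, which forces $s_*$ there. Conversely, any original tiling extends to the new tiles: take $a=1$ on the bottom row, $a=2$ on the top row and $a=0$ elsewhere, and define $b$ likewise on the columns.

Next we make the side odd. Replace each tile $s$ of the new set by four tiles $(s,i,j)$ with $i,j\in\{0,1\}$. The allowed horizontal pairs are $((s,0,j),(s,1,j))$ for all $s$, and $((s,1,j),(s',0,j))$ for all previously allowed horizontal pairs $(s,s')$. Define the vertical pairs in the same way, with the roles of $i$ and $j$ exchanged. Give both prescribed corner tiles the bits $(0,0)$, and let $N=2N'-1$. The tilings of the $N\times N$ grid are then exactly the maps

$$(x,y)\mapsto\big(\tau(\lfloor x/2\rfloor,\lfloor y/2\rfloor),\ x\bmod2,\ y\bmod2\big),$$

where $\tau$ is a tiling of the $N'\times N'$ grid.

The resulting tile set $\Sigma$ does not depend on $N'$. Apply Theorem 4 with $q=q_0$ and $r=(2q^2)^8$, and take $(\alpha,\beta,\gamma)=(0,1,\infty)$. The number of stripes is $|S|+1=O(|\Sigma|^2)$, which is bounded by a constant $k_0$. The construction takes time polynomial in $\log N'$. By (4), a tour of cost at most $q$ exists if and only if a tiling exists. This proves NEXP-hardness.

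Finally, $\mathrm{NP}\ne\mathrm{NEXP}$ by the nondeterministic time hierarchy theorem. So no NEXP-complete problem lies in NP, or in P. ∎

### Proof of Theorem 3

The correlation polytope is $\mathrm{COR}(N)=\operatorname{conv}\{zz^{\mathsf T}:z\in\{0,1\}^N\}$. It has $2^N$ vertices. Fiorini, Massar, Pokutta, Tiwary and de Wolf [6] proved that its extension complexity is exponential, and Kaibel and Weltge [14] proved that it is at least $1.5^N$.

For odd $N\ge3$, use the tiles $(x,y,u,v)$ with $0\le x,y<N$ and $u,v\in\{0,1\}$, subject only to $u=v$ when $x=y$. Define $H,V,\Sigma_0,\Sigma_1$ as in the proof of Theorem 1. The tilings are exactly the maps

$$(x,y)\mapsto(x,y,z_x,z_y),\qquad z\in\{0,1\}^N .$$

In such a tiling, the tile $(x,y,1,1)$ occurs $z_xz_y$ times.

Apply Theorem 4 with $q=q_0$ and $r=(2q^2)^8$, so that $N\le n\le N^{O(1)}$. By (4) with costs $0,1,2$, the convex hull of the length vectors of tight tours is a face of $EL(n)$. Apply the map from Theorem 4(b) and keep only the coordinates $(x,y,1,1)$. This maps the face linearly onto $\mathrm{COR}(N)$.

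Passing to a face or to a linear image increases neither the number of vertices nor the extension complexity. So $EL(n)$ has at least $2^N$ vertices and extension complexity at least $1.5^N$. Since $N\ge n^{\Omega(1)}$, the theorem follows. ∎

## 7. A consequence for edge-length multisets, and open questions

The Buratti–Horak–Rosa conjecture [13] concerns Hamiltonian *paths* on $\mathbb Z_n$. It says that a multiset of $n-1$ lengths is realized by such a path if and only if, for each divisor $d$ of $n$, at most $n-d$ of the lengths are multiples of $d$. With at most $k$ distinct lengths, it suffices to test the greatest common divisors of $n$ with subsets of these lengths. So for fixed $k$ the criterion can be checked in time polynomial in $\log n$. No such criterion exists for cycles.

**Corollary 9.** *Fix $k\ge k_0$. Given $n$ and at most $k$ lengths with their multiplicities, all in binary, the problem of deciding whether a tour of $\mathbb Z_n$ has exactly this multiset of lengths is not in NP.*

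*Proof.* Otherwise the $k$-stripe problem would be in NP: guess the multiplicities together with a certificate that a tour realizes them, and check the cost. This contradicts Theorem 2. ∎

The constant $k_0$ from our proof is large, and the complexity of the three-stripe problem remains open. Theorem 1 rules out a fully polynomial-time approximation scheme unless P = NP. It leaves open whether the factor 2 can be improved, and whether a polynomial-time approximation scheme exists.

## References

[1] A. Beal, Y. Bouabida, S. C. Gutekunst, A. Rustad. Circulant TSP special cases: easily-solvable cases and improved approximations. *Operations Research Letters*, 2024.

[2] R. E. Burkard, V. G. Deĭneko, R. van Dal, J. A. A. van der Veen, G. J. Woeginger. Well-solvable special cases of the traveling salesman problem: a survey. *SIAM Review* 40, 1998.

[3] R. E. Burkard, W. Sandholzer. Efficiently solvable special cases of bottleneck travelling salesman problems. *Discrete Applied Mathematics* 32, 1991.

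[4] B. Codenotti, I. Gerace, S. Vigna. Hardness results and spectral techniques for combinatorial problems on circulant graphs. *Linear Algebra and its Applications* 285, 1998.

[5] E. de Klerk, C. Dobre. A comparison of lower bounds for the symmetric circulant traveling salesman problem. *Discrete Applied Mathematics* 159, 2011.

[6] S. Fiorini, S. Massar, S. Pokutta, H. R. Tiwary, R. de Wolf. Linear vs. semidefinite extended formulations: exponential separation and strong lower bounds. *STOC*, 2012.

[7] R. S. Garfinkel. Minimizing wallpaper waste, part 1: a class of traveling salesman problems. *Operations Research* 25, 1977.

[8] I. Gerace, F. Greco. The travelling salesman problem in symmetric circulant matrices with two stripes. *Mathematical Structures in Computer Science* 18, 2008.

[9] P. C. Gilmore, E. L. Lawler, D. B. Shmoys. Well-solved special cases. In *The Traveling Salesman Problem*, Wiley, 1985.

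[10] D. Gottesman, S. Irani. The quantum and classical complexity of translationally invariant tiling and Hamiltonian problems. *Theory of Computing* 9, 2013. arXiv:0905.2419.

[11] S. C. Gutekunst. Circulant TSP: vertices of the edge-length polytope and superpolynomial lower bounds. arXiv:2506.10758, 2025.

[12] S. C. Gutekunst, B. Jin, D. P. Williamson. The two-stripe symmetric circulant TSP is in P. *Mathematical Programming*, 2025. arXiv:2207.10254.

[13] P. Horak, A. Rosa. On a problem of Marco Buratti. *Electronic Journal of Combinatorics* 16, 2009.

[14] V. Kaibel, S. Weltge. A short proof that the extension complexity of the correlation polytope grows exponentially. *Discrete & Computational Geometry* 53, 2015. arXiv:1307.3543.

[15] D. Marx. On the optimality of planar and geometric approximation schemes. *FOCS*, 2007.

[16] R. A. Rankin. A campanological problem in group theory. *Proceedings of the Cambridge Philosophical Society* 44, 1948.
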